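\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\EX}{\mathrm{Ex}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\pw}{\mathsf{pw}}
\newcommand{\sdp}{\mathsf{sdp}}
\newcommand{\lp}{\mathsf{lp}}
\newcommand{\tl}{\mathsf{tail}}
\newcommand{\hd}{\mathsf{head}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\algo}[1]{\begin{center}\fbox{\begin{minipage}{0.94\textwidth}#1\end{minipage}}\end{center}}

\title{Approximating Every Constraint Satisfaction Problem\\ with Fewer Queries than Variables}
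\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the optimum of a constraint satisfaction problem (CSP) on $n$ variables can be approximated with $o(n)$ degree and neighbor queries. We determine the threshold ratio for every CSP on instances of super-constant density $d$. Here $d$ is the number of constraints per variable, divided by the maximum number of constraints that share a pair of variables. The threshold is the integrality ratio of a non-convex relaxation, in which every constraint is given a \emph{pairwise independent} distribution over its local assignments. Every smaller ratio can be achieved with $O(n/\sqrt d)$ queries, and every larger ratio requires $\Omega(n)$ queries. At density $\Theta(n)$ this gives a trichotomy: apart from two threshold values, each ratio has query complexity $O(1)$, $\Theta(\sqrt n)$ or $\Theta(n)$.

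We also show that every ratio below that of the basic semidefinite relaxation can be achieved in \emph{time} $\tO(n/\sqrt d)$. Under the Unique Games Conjecture, this matches the best ratio achievable in polynomial time.
\end{abstract}

\section{Introduction}

A constraint satisfaction problem (CSP) is given by an alphabet $\Sigma$ of size $q$, an arity $k\ge2$, and a finite family $\cF$ of nonzero payoff functions $f:\Sigma^k\to[0,1]$. An instance $I$ has a set $V$ of $n$ variables and a multiset of $m$ constraints. A constraint $C$ applies some $f_C\in\cF$ to distinct variables $v_1(C),\dots,v_k(C)$. The value $\val(I)$ is the maximum, over assignments $x:V\to\Sigma$, of the average payoff. Max-Cut, Max-E$k$-SAT, Unique Games and hypergraph coloring all have this form. A \emph{$\rho$-approximation} is a number in $[\rho\cdot\val(I),\val(I)]$.

We work in the incidence-list model. A degree query returns the number $\deg(v)$ of constraints that contain $v$, and a neighbor query $(v,i)$ returns the $i$th of them. A sample of $O(n)$ random constraints preserves the value of every assignment up to a small error, so about $n$ queries suffice for any ratio $\rho<1$.

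The situation for the arboricity of a graph used to be similar: sparsification gave $\tO(n)$ queries. Eden, Mossel and Ron~\cite{EMR} asked whether one can do better when the arboricity $\alpha$ is super-constant, and obtained an $O(\log^2n)$-factor approximation with $\tO(n/\alpha)$ queries. Dai, Ghaffari and Portmann~\cite{DGP} improved the factor to a constant. Both algorithms simulate a peeling process that is specific to arboricity. Here we study the general form of their question:

\medskip
\emph{Which optimization problems can be approximated with $o(n)$ queries once the input has super-constant density, and how well?}
\medskip

We answer it for all CSPs. The \emph{codegree} $\Delta$ of an instance is the maximum number of constraints that contain the same two variables, and its \emph{density} is $m/(n\Delta)$. For a simple graph this is half the average degree.\footnote{Dividing by $\Delta$ is necessary. Approximating Max-Cut within a ratio close to $1$ takes $\Omega(n)$ queries on bounded-degree graphs~\cite{BOT}, and duplicating every edge increases $m/n$ without making the task easier.} We make no assumption about expansion or about the individual degrees.

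\begin{dfn}[Three relaxations]\label{def:relax}
A \emph{local solution} consists of a distribution $p_v$ on $\Sigma$ for each variable, and a distribution $\mu_C$ on $\Sigma^k$ for each constraint, whose $i$th marginal $\mu_C^i$ is $p_{v_i(C)}$. Its value is $\EX_C\EX_{\mu_C}[f_C]$. Write $\mu_C^{ij}$ for the pair marginals, and $\Cov(p)=\diag(p)-pp^T$.
\begin{itemize}
\item $\lp(I)$ is the maximum value of a local solution.
\item $\sdp(I)$ is the maximum over local solutions for which some positive semidefinite matrix $K$, indexed by $V\times\Sigma$, has blocks $K_{vv}=\Cov(p_v)$ for all $v$, and $K_{v_iv_j}=\mu_C^{ij}-p_{v_i}p_{v_j}^T$ for all $C$ and $i\ne j$.
\item $\pw(I)$ is the maximum over local solutions in which every $\mu_C$ is pairwise independent.
\end{itemize}
For each relaxation $\mathsf R$, let $\rho_{\mathsf R}=\inf_I\val(I)/\mathsf R(I)$.
\end{dfn}

The first two are the basic LP and the basic SDP~\cite{Rag}. The third is the case in which $K$ is block diagonal. Hence $\val\le\pw\le\sdp\le\lp$ and $\rho_\lp\le\rho_\sdp\le\rho_\pw$.

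Throughout, hidden constants depend on $\cF$ and on the accuracy, and $\tO(\cdot)$ also hides powers of $\log n$. Algorithms receive $n$ and a lower bound $d\ge1$ on the density, and must succeed with probability $2/3$.

\begin{thm}\label{thm:upper}
For every CSP and every $\eps>0$, there is an algorithm that estimates $\pw(I)$ to within $\pm\eps$ using $O(n/\sqrt d)$ queries. Its running time is $2^{O(n/d)}+\tO(n/\sqrt d)$.
\end{thm}

\begin{thm}\label{thm:lower}
For every instance $I_0$ and every $\eps>0$ there is $D_0$ such that the following holds for all $D=D(n)\ge D_0$. Distinguishing $\val(I)\ge\pw(I_0)-\eps$ from $\val(I)\le\val(I_0)+\eps$ requires $\Omega(n)$ queries. This is so even if the algorithm may also draw uniformly random constraints, and even if $I$ is promised to have $\Theta(nD)$ constraints and codegree $O(\log n+D/n)$, or codegree $O(1)$ when $D\le n^{0.99}$.

With $\lp(I_0)$ in place of $\pw(I_0)$, the same holds with $\Omega(\sqrt n)$ queries. All constants may depend on $I_0$.
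\end{thm}

\begin{cor}\label{cor:main}
Fix a CSP and $\rho\in(0,1)$, and let $c>0$ be a sufficiently small constant. For $1\le d\le cn$, the query complexity of $\rho$-approximation on instances of density at least $d$ is as follows.
\begin{center}
\begin{tabular}{l|ccc}
 & $\rho<\rho_\lp$ & $\rho_\lp<\rho<\rho_\pw$ & $\rho>\rho_\pw$\\ \hline
every $d$ & $O(n/d)$ & $O(n/\sqrt d)$ and $\Omega(\sqrt n)$ & $\Theta(n)$\\
$d=cn$ & $O(1)$ & $\Theta(\sqrt n)$ & $\Theta(n)$
\end{tabular}
\end{center}
\end{cor}

The algorithm of Theorem~\ref{thm:upper} solves NP-hard problems, so one cannot expect it to be fast. Our last theorem gives up only what polynomial-time algorithms have to give up.

\begin{thm}\label{thm:time}
For every CSP and every $\rho<\rho_\sdp$, a $\rho$-approximation can be computed with $O(n/\sqrt d)$ queries and in time $\tO(n/\sqrt d)$.
\end{thm}

Raghavendra~\cite{Rag} showed that every ratio above $\rho_\sdp$ is NP-hard under the Unique Games Conjecture (a proof of which was announced in~\cite{OAI}). This remains true at density $n^{0.99}$: replacing each variable by $b$ copies, and each constraint by all its $b^k$ copies, preserves the value and multiplies the density by $b$. None of our proofs uses the conjecture.

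\paragraph{Examples.}
For Max-Cut the three ratios are $1/2$, $0.878\ldots$ and $1$. More generally, let $\cF$ consist of a predicate $P:\{\pm1\}^k\to\{0,1\}$ with all patterns of negations. Let $I_0$ apply all $2^k$ of these to the same $k$ variables, so that $\val(I_0)=\widehat P(\emptyset)$.
\begin{itemize}
\item \emph{All ratios below $1$ are achievable with $o(n)$ queries if and only if $P$ has Fourier degree at most $2$.} If the degree is at most $2$, then rounding the variables independently preserves the value of a pairwise independent solution. If $\widehat P(A)\neq0$ for some $|A|\ge3$, then the distributions $2^{-k}(1\pm\prod_{i\in A}x_i)$ give $\pw(I_0)\ge\val(I_0)+|\widehat P(A)|$.
\item If $P^{-1}(1)$ supports a pairwise independent distribution with uniform marginals, then $\pw(I_0)=1$. The threshold is then the ratio of a random assignment, for instance $7/8$ for Max-E3-SAT.
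\item For conjunctions of $k$ literals, $\lp(I_0)=1/2$, so $\rho_\lp\le2^{1-k}$. On the other hand $\rho_\pw=\Theta(k/2^k)$, by the SDP rounding of~\cite{CMM} and the existence of pairwise independent spaces of size at most $2k$. For large $k$, all three ranges of Corollary~\ref{cor:main} are nonempty.
\end{itemize}

We do not determine the exact complexity in the middle range when $d=o(n)$, or the threshold when the degree is a fixed constant. Our results concern average payoffs, and do not improve the approximation factor for arboricity itself.

\subsection{A high-level description of the algorithms}

\paragraph{Landmarks and wedges.}
We sample $O(n/d)$ \emph{landmark} variables, and try all assignments to them. A typical variable $v$ shares a constraint with a constant number of landmarks, but finding one takes $d$ queries. Doing so for $n/d$ variables already costs $n$. We therefore connect $v$ to the landmarks by paths of length two, which we call \emph{wedges}. Each landmark samples $O(\sqrt d)$ neighbors, and so does $v$. The collisions give $v$ a constant number of wedges that end at landmarks. We show that, for any fixed test, these wedges behave like truly random ones.

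\paragraph{What wedges can learn.}
Fix an optimal assignment $x$. We maintain a prediction $p(v)$ of $x(v)$, which is a distribution on $\Sigma$, and group the constraints into classes by the predictions of their variables. Suppose that within some class, the prediction error at one position is correlated with some function of the variable at another position. By Cauchy--Schwarz, the errors at the two ends of a wedge are then correlated. The errors at the landmarks are known, so we can improve the predictions. After a constant number of improvements no such correlation remains. At that point $x$ is nearly pairwise independent within each class. We may not have learned $x$, but we have learned a pairwise independent solution that is about as good.

\paragraph{Why nothing more can be learned.}
Plant a hidden assignment using pairwise independent distributions. A neighbor query fixes one variable of a constraint, and each other variable on its own is uninformative. In the second moment of the likelihood ratio, each query therefore contributes only the \emph{square} of the overlap between two random assignments. This square is of order $1/n$.

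\paragraph{Avoiding the enumeration.}
For Theorem~\ref{thm:time} we make the predictions depend \emph{linearly} on the values of the landmarks. A quadratic objective in the predictions then becomes a sparse quadratic form in $O(n/d)$ unknowns, whose semidefinite relaxation can be solved in near-linear time. A constant number of such objectives, chosen by multiplicative weights, enforce the constraints of the basic SDP.

\subsection{Comparing our results to previous work}

\subsubsection{Related results in the incidence-list model}
The closest work is that of Yoshida~\cite{Yos}. He showed that on bounded-degree instances the ratio of the basic LP can be approached with $O(1)$ queries, and that beating it requires $\Omega(\sqrt n)$ queries. The statements about $\rho_\lp$ above are versions of his theorem for large density, and we follow him in building hard inputs from an integrality gap. Linear lower bounds were known for particular bounded-degree problems~\cite{BOT,Yos2}, and for testing satisfiability of all CSPs of unbounded width~\cite{Fei}. Sublinear algorithms that go beyond the LP were known for tasks such as testing bipartiteness~\cite{GR}, and for Max-Cut and Unique Games on expanders~\cite{PY}. To our knowledge, there was no earlier characterization of the ratios achievable with $o(n)$ queries, and no earlier $o(n)$-query algorithm attaining the SDP ratio for general CSPs.

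\subsubsection{Related results in other models}
If one may ask whether a given tuple is a constraint, then instances with $\Omega(n^k)$ constraints can be approximated arbitrarily well with $O(1)$ queries~\cite{GGR,AVKK}. Our lower bound does not apply to such queries. Sampling about $n/d$ vertices preserves the maximum cut~\cite{FS,BHHS,BW}, but reading their lists takes about $n$ neighbor queries. With the whole input available, Steurer~\cite{Ste} attains the SDP ratio in near-linear time. Recent streaming lower bounds for all CSPs are governed by the basic LP~\cite{FMW,STV}.

Several of our tools have earlier sources. Enumerating assignments to a sample is due to~\cite{AKK,GGR}, and counting collisions of walks to~\cite{GR}. Our predictions are evaluated by recursing on sampled neighbors, as in~\cite{EMR}. The improvement step is an energy argument in the style of~\cite{FK,TTV}. Claim~\ref{clm:pool} is in the spirit of the amortized edge sampling of~\cite{EMRu}, and Claims~\ref{clm:repair} and~\ref{clm:round} adapt the smoothing argument of~\cite{RS}. Pairwise independence as a source of hardness comes from Austrin and Mossel~\cite{AM}; see also~\cite{FPV} for planted instances.

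\section{Preliminaries}\label{sec:prel}

Let $\pi(v)=\deg(v)/(km)$. Variables of degree $0$ play no role. Norms and inner products of functions on $V$ are taken with respect to $\pi$, and $\|\cdot\|$ is the $L^2$ norm. We write $e_\sigma$ for the indicator vector of $\sigma\in\Sigma$. Arithmetic operations have unit cost.

\begin{dfn}[Arcs and wedges]
An \emph{arc} is a triple $a=(C,i,j)$ with $i\ne j$. Its tail is $\tl(a)=v_i(C)$ and its head is $\hd(a)=v_j(C)$. A \emph{wedge} is a pair of arcs $(a,b)$ with the same head. It \emph{starts} at $\tl(a)$ and \emph{ends} at $\tl(b)$. In a \emph{random wedge from $v$}, the arc $a$ is uniform among those with tail $v$, and $b$ is uniform among those with head $\hd(a)$. For a function $\phi$ on wedges, $\bar\phi(v)$ is its expectation on a random wedge from $v$.
\end{dfn}

The tail and the head of a uniform arc both have distribution $\pi$. If $v\sim\pi$, then so do the common head and the end of a random wedge from $v$. Let $P(u,w)$ be the probability that a uniform arc has tail $u$ and head $w$. The algorithms use the density only through the bound
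\begin{equation}\label{eq:spread}
P(u,w)\le\frac{\Delta}{k(k-1)m}\le\frac1{nd},
\end{equation}
which also shows that $d\le n$.

\begin{clm}\label{clm:pool}
Let $\eta\in(0,1)$. After $O(n/(\eta^2d))$ degree queries, with probability at least $0.99$ we have an \emph{$\eta$-sampler}. This is a procedure that uses $O(1)$ queries to draw a variable, or a constraint, from a fixed distribution within total variation distance $\eta$ of $\pi$, or of the uniform distribution, respectively.
\end{clm}
\begin{proof}
Query the degrees of $t=\lceil10^4n/(\eta^2d)\rceil$ uniform variables $u_1,\dots,u_t$. To draw a variable, choose some $u_i$ with probability proportional to its degree, and return the head of a uniform arc with tail $u_i$. The output distribution is proportional to $\nu(w)=\frac nt\sum_iP(u_i,w)$. We have $\EX[\nu(w)]=\pi(w)$, and by~\eqref{eq:spread},
\[
\mathrm{Var}[\nu(w)]\le\frac nt\sum_uP(u,w)^2\le\frac{\pi(w)}{td}.
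\]
By Cauchy--Schwarz, $\EX\sum_w|\nu(w)-\pi(w)|\le\sqrt{n/(td)}\le\eta/100$. With probability $0.99$ the sum is at most $\eta$, and then the normalization of $\nu$ is within total variation distance $\eta$ of $\pi$. To draw a constraint, return a uniform constraint containing the drawn variable.
\end{proof}

For a distribution $\mu$ on $\Sigma$ or on $\Sigma^k$, let $\mu^\gamma$ be obtained by independently replacing each coordinate, with probability $\gamma$, by a uniform symbol. A \emph{pair system} consists of vectors $\nu^1,\dots,\nu^k\in\mathbb R^\Sigma$, each with sum $1$, and real matrices $\nu^{ij}$, for $i<j$, with row sums $\nu^i$ and column sums $\nu^j$.

\begin{clm}\label{clm:repair}
For every $\gamma\in(0,1)$ there is $\delta=\delta(\gamma)>0$ with the following property. Suppose that the matrices of a pair system are entrywise within $\delta$ of the pair marginals of $\mu^\gamma$. Then they are the pair marginals of a distribution $\mu'$ at total variation distance at most $2k\gamma$ from $\mu$.
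\end{clm}
\begin{proof}
Let $\zeta^i,\zeta^{ij}$ be the pair system minus the corresponding marginals of $\mu^\gamma$. Each has total sum $0$. Direct summation shows that
\[
\zeta(a)=q^{2-k}\sum_{i<j}\zeta^{ij}(a_i,a_j)-(k-2)q^{1-k}\sum_i\zeta^i(a_i)
\]
has pair marginals $\zeta^{ij}$. Also $|\zeta(a)|=O(\delta)$, while $\mu^\gamma(a)\ge(\gamma/q)^k$. For small $\delta$, then, $\mu'=\mu^\gamma+\zeta$ is a distribution within distance $k\gamma$ of $\mu^\gamma$, which is within $k\gamma$ of $\mu$.
\end{proof}

\begin{dfn}[The discretized instance]\label{def:net}
Given a rational $\gamma\in(0,1)$, let $\cN$ be a finite set of rational distributions on $\Sigma$ such that every distribution $p$ is entrywise within $\delta(\gamma)/4$ of some $[p]\in\cN$. For $f\in\cF$ and $\nu_1,\dots,\nu_k\in\cN$, let $f^*(\nu_1,\dots,\nu_k)$ be the maximum of $\EX_\mu[f]$ over pairwise independent $\mu$ with marginals $\nu_1^\gamma,\dots,\nu_k^\gamma$. Let $I^*$ be the instance over the alphabet $\cN$ obtained by replacing each $f_C$ by $f_C^*$.
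\end{dfn}

The noise operation does not increase entrywise distances. Hence Claim~\ref{clm:repair} gives:
\begin{equation}\label{eq:robust}
\text{if each $\mu^{ij}$ is entrywise within $\delta$ of $\nu_i\nu_j^T$, then}\quad f^*(\nu_1,\dots,\nu_k)\ge\EX_\mu[f]-2k\gamma .
\end{equation}

\begin{clm}\label{clm:compose}
$\pw(I)-2k\gamma\le\val(I^*)\le\pw(I^*)\le\pw(I)$.
\end{clm}
\begin{proof}
For the first inequality, take an optimal pairwise independent solution, assign $[p_v]$ to $v$, and apply~\eqref{eq:robust}. For the last, take a pairwise independent solution of $I^*$. For each $C$, draw $(\nu_1,\dots,\nu_k)$ from its local distribution, and then draw from the distribution that attains $f_C^*(\nu_1,\dots,\nu_k)$. The $i$th marginal is $\EX[\nu_i^\gamma]$, which depends only on $v_i(C)$. The pair marginals are $\EX[\nu_i^\gamma(\nu_j^\gamma)^T]=\EX[\nu_i^\gamma]\EX[\nu_j^\gamma]^T$. This is a pairwise independent solution of $I$ with the same value.
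\end{proof}

\section{The algorithm}\label{sec:alg}

In this section we show how to compute, for every CSP, a number $Z$ such that
\begin{equation}\label{eq:sandwich}
\val(I)-\eps\le Z\le\pw(I)+\eps.
\end{equation}
Theorem~\ref{thm:upper} will follow by running this algorithm on $I^*$.

\subsection{The procedures \textsf{Build-Table} and \textsf{Estimate-Value}}

The first procedure selects landmarks, and defines for each variable $v$ a short list $L(v)$ of wedges from $v$ that end at landmarks. In the analysis, the lists of all variables are drawn in advance. The algorithm draws a list only when it first needs it, and stores it. An average over an empty list is $0$.

\algo{\textbf{Build-Table}$(\xi)$ \hfill (uses an $\eta$-sampler, where $\eta=\xi/21$)
\begin{enumerate}
\item Set $s=\lceil n/(\eta^4d)\rceil$, $r=\lceil\sqrt d/\eta^2\rceil$ and $J=\lceil\eta^{-2}\rceil$.
\item Draw landmarks $u_1,\dots,u_s$ from the sampler. For each $i$, draw uniform arcs $b_{i1},\dots,b_{ir}$ with tail $u_i$. Store these arcs by their heads.
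\item To generate $L(v)$, draw uniform arcs $a_1,\dots,a_r$ with tail $v$. Give each pair $(a_l,b_{ij})$ with a common head $w$ the weight $1/\deg(w)$. Let $L(v)$ consist of $J$ such pairs, drawn independently in proportion to their weights. If there is no such pair, $L(v)$ is empty.
\end{enumerate}}

We turn to the second procedure. Assume that $\eps$ is rational, and take $\delta$, $\cN$ and $f^*$ from Definition~\ref{def:net} with $\gamma=\eps/(8k)$. Set
\[
G=|\cF||\cN|^k,\qquad \beta=\frac{\eps\delta}{16k^2G},\qquad\theta=\frac{\beta^2}2,\qquad T=\lceil\theta^{-2}\rceil+1,\qquad\xi=\frac{\theta}{100T}.
\]
A \emph{predictor} $p$ maps each variable to a distribution on $\Sigma$. The \emph{class} of a constraint $C$ under $p$ is $(f_C,[p(v_1)],\dots,[p(v_k)])$, where $v_i=v_i(C)$. There are $G$ possible classes. The \emph{score} of $p$ is $\EX_C\,f_C^*([p(v_1)],\dots,[p(v_k)])$. For a class $c$ and positions $i\ne j$, the \emph{test} $g_{p,c,i,j}$ is the indicator function of the arcs $(C,i,j)$ for which $C$ has class $c$ under $p$.

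Suppose that we have $T$ tables, with lists $L_1,\dots,L_T$, and let $S$ be the set of all their landmarks. A \emph{program} consists of a labeling $z:S\to\Sigma$ and a sequence of at most $T$ instructions $(c,i,j,\sigma)$. It defines predictors $p_0,p_1,\dots$, and outputs the last one. Here $p_0(v)$ is uniform. If the $t$th instruction is $(c,i,j,\sigma)$ and $g=g_{p_{t-1},c,i,j}$, then
\begin{equation}\label{eq:update}
\begin{split}
h_t(v)&=\avg_{(a,b)\in L_t(v)}g(a)g(b)\,\big(e_{z(\tl(b))}-p_{t-1}(\tl(b))\big)_\sigma,\\
p_t(v)&=\mathrm{Proj}\big(p_{t-1}(v)+\theta h_t(v)e_\sigma\big),
\end{split}
\end{equation}
where $\mathrm{Proj}$ is the Euclidean projection onto the set of distributions.

\algo{\textbf{Estimate-Value}$(\eps)$
\begin{enumerate}
\item Construct a $(\xi/21)$-sampler. Invoke \textsf{Build-Table}$(\xi)$ independently $T$ times.
\item Let $M$ be the number of programs. Draw $\lceil8\eps^{-2}\ln(200M)\rceil$ constraints from the sampler.
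\item Estimate the score of each program's output by its average over these constraints. \textbf{Return} the largest estimate.
\end{enumerate}}

\subsection{A road-map of the analysis}

Claim~\ref{clm:wedge} shows that the lists can stand in for random wedges. Claim~\ref{clm:stable} uses this to show that some program outputs a predictor that no test can improve. Claim~\ref{clm:score} shows that such a predictor has score at least about $\val(I)$. No predictor has score above $\pw(I)$, and there are few enough programs to estimate all scores from one sample.

\subsection{Correctness}

We condition on the success of Claim~\ref{clm:pool}.

\begin{clm}\label{clm:wedge}
For every function $\phi$ from wedges to $[-1,1]$ that is fixed before \textsf{Build-Table}$(\xi)$ is invoked,
\[
\EX\;\EX_{v\sim\pi}\Big|\avg_{(a,b)\in L(v)}\phi(a,b)-\bar\phi(v)\Big|\le\xi .
\]
\end{clm}
\begin{proof}
Let $X_{lij}=\phi(a_l,b_{ij})/\pi(w)$ if $a_l$ and $b_{ij}$ have a common head $w$, and $X_{lij}=0$ otherwise. Let $M_v(\phi)$ be the average of these $sr^2$ terms.

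Assume first that the landmarks have distribution exactly $\pi$. Then each $b_{ij}$ is a uniform arc, so $\EX[M_v(\phi)]=\bar\phi(v)$ and $\EX[\,|X_{lij}|\mid a_l]\le1$.

Call a variable $u$ \emph{light} if $\pi(u)<\eta/n$. For $v\sim\pi$, a random wedge from $v$ has a light start, head or end with probability at most $3\eta$. By unbiasedness, the restriction of $\phi$ to such wedges contributes at most $6\eta$ to $\EX\,\EX_v|M_v(\phi)-\bar\phi(v)|$.

Now let $\phi$ vanish on these wedges. We fix $v$ and bound the covariance of $X=X_{lij}$ and $X'=X_{l'i'j'}$.
\begin{itemize}
\item If $i\ne i'$ and $l\ne l'$, they are independent.
\item If $i\ne i'$ and $l=l'$, they are independent given $a_l$, so $\EX|XX'|\le1$.
\item If $i=i'$ and $(l,j)\ne(l',j')$, then $X$ does not depend on one of the arcs $a_{l'},b_{ij'}$. Condition on everything except this arc. Let $u$ be its tail, and let $w$ be the head of the other arc of $X'$. If $u$ or $w$ is light then $X'=0$. Otherwise, by~\eqref{eq:spread}, the conditional expectation of $|X'|$ is at most $P(u,w)/(\pi(u)\pi(w))\le n/(\eta^2d)$. Hence $\EX|XX'|\le n/(\eta^2d)$.
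\item If all indices agree, then $\EX[X^2]\le(n/\eta)\EX|X|\le n/\eta$.
\end{itemize}
Since $X$ and $X'$ have the same mean, their covariance is at most $\EX|XX'|$. Therefore
\[
\mathrm{Var}[M_v(\phi)]\le\frac1r+\frac n{\eta^2ds}+\frac n{\eta sr^2}\le3\eta^2 .
\]
For general $\phi$ we conclude that $\EX\,\EX_v|M_v(\phi)-\bar\phi(v)|\le8\eta$.

Next, couple each actual landmark and its arcs with an ideal one, so that they differ with probability at most $\eta$. If $v\sim\pi$ then $\hd(a_l)\sim\pi$. Thus each landmark, whatever its arcs are, contributes exactly $1/s$ to the expectation of $M_v(1)$. Passing to the actual landmarks therefore adds at most $2\eta$ to the error, for a total of $10\eta$.

Finally, $L(v)$ is sampled from a distribution under which $\phi$ has mean $M_v(\phi)/M_v(1)$, read as $0$ if $M_v(1)=0$. This differs from $M_v(\phi)$ by at most $|M_v(1)-1|$. The bound above, applied to the constant function, shows that this difference has expectation at most $10\eta$. Drawing $J$ samples adds an expected error of at most $\eta$. The total is $21\eta=\xi$.
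\end{proof}

Fix an optimal assignment $x$, and let $X(v)=e_{x(v)}$. For a function $g$ on arcs, define the operator
\[
(U_gy)(w)=\EX[\,g(a)\,y(\tl(a))\mid\hd(a)=w\,].
\]
Call a predictor $p$ \emph{stable} if $\|U_g(X_\sigma-p_\sigma)\|\le\beta$ for every test $g=g_{p,c,i,j}$ and every $\sigma\in\Sigma$.

\begin{clm}\label{clm:stable}
With probability at least $0.99$, some program outputs a stable predictor.
\end{clm}
\begin{proof}
Let $z$ be the restriction of $x$ to $S$. We reveal the tables one at a time, and stop as soon as the current predictor is stable. If $p_{t-1}$ is not stable, choose as the $t$th instruction a test $g$ and a symbol $\sigma$ that witness this. Put $y=X_\sigma-(p_{t-1})_\sigma$ and $\phi(a,b)=g(a)g(b)y(\tl(b))$. Given their common head, the two arcs of a random wedge from $v\sim\pi$ are independent. Hence
\[
\langle y,\bar\phi\rangle=\|U_gy\|^2>2\theta .
\]
The function $\phi$ depends only on $x$ and on the first $t-1$ tables, and $h_t(v)$ is its average over $L_t(v)$. By Claim~\ref{clm:wedge} and Markov's inequality, $\EX_v|h_t(v)-\bar\phi(v)|\le\theta$ except with probability $1/(100T)$. In that case $\langle y,h_t\rangle\ge\theta$. Projection does not increase the distance to $X(v)$, and $|h_t|\le1$, so
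\[
\|X-p_t\|^2\le\|X-p_{t-1}\|^2-2\theta\langle y,h_t\rangle+\theta^2\le\|X-p_{t-1}\|^2-\theta^2 .
\]
Since $\|X-p_0\|^2\le1$, this cannot happen $T$ times.
\end{proof}

\begin{clm}\label{clm:score}
Every predictor has score at most $\pw(I)$. A stable predictor has score at least $\val(I)-\eps/2$.
\end{clm}
\begin{proof}
A score is the value of an assignment to $I^*$, so the first statement follows from Claim~\ref{clm:compose}.

Let $p$ be stable. Consider a class $c=(f,\nu_1,\dots,\nu_k)$ that contains a fraction $\omega\ge\eps/(4G)$ of the constraints. For $\psi:V\to[0,1]$, $i\ne j$ and $g=g_{p,c,i,j}$,
\[
\Big|\EX\big[(X_\sigma-p_\sigma)(v_i)\,\psi(v_j)\mid C\in c\big]\Big|=\frac{k(k-1)}\omega\,\big|\langle U_g(X_\sigma-p_\sigma),\psi\rangle\big|\le\frac\delta4 .
\]
Apply this to both terms on the right of the identity
\[
X_\sigma(v_i)X_\tau(v_j)-p_\sigma(v_i)p_\tau(v_j)=(X_\sigma-p_\sigma)(v_i)X_\tau(v_j)+(X_\tau-p_\tau)(v_j)p_\sigma(v_i).
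\]
Within the class, $p_\sigma(v_i)p_\tau(v_j)$ is within $\delta/2$ of $\nu_i(\sigma)\nu_j(\tau)$. Thus the distribution $\mu$ of $(x(v_1),\dots,x(v_k))$, for $C$ uniform in the class, satisfies the hypothesis of~\eqref{eq:robust}. So $f^*(\nu_1,\dots,\nu_k)$ is at least the average payoff of $x$ on the class, minus $2k\gamma=\eps/4$. The remaining classes contain at most an $\eps/4$ fraction of the constraints.
\end{proof}

\subsection{Bounding the query complexity}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Given the tables, all $M$ predictors are fixed, and the constraints of Step~2 are independent of them. By Hoeffding's inequality, with probability $0.99$ all estimates are within $\eps/4$ of their expectations. These are within $\xi\le\eps/4$ of the true scores. By Claims~\ref{clm:pool}, \ref{clm:stable} and~\ref{clm:score}, the output satisfies~\eqref{eq:sandwich} with probability at least $0.97$.

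The sampler and the tables cost $O(n/d)+O(Tsr)=O(n/\sqrt d)$ queries. A list costs $O(\sqrt d)$ queries and $\tO(\sqrt d)$ time: we first choose $a_l$, using the number of stored arcs with its head, and then choose one of those arcs.

By~\eqref{eq:update}, $p_t(v)$ is determined by $L_t(v)$ and by the values of $p_{t-1}$ at $v$ and at the at most $2kJ$ variables in the constraints of $L_t(v)$. \emph{These variables do not depend on the program.} Hence $O((2kJ+1)^T)=O(1)$ lists suffice to evaluate all programs at $v$. As $\ln M=O(|S|)=O(n/d)$, Step~3 uses $O(n/d)\cdot O(\sqrt d)$ queries. The running time is $2^{O(n/d)}+\tO(n/\sqrt d)$.

To estimate $\pw(I)$, form $I^*$ with $2k\gamma\le\eps/2$ and run \textsf{Estimate-Value}$(\eps/2)$ on it. Each query to $I^*$ is one query to $I$. By~\eqref{eq:sandwich} and Claim~\ref{clm:compose}, the result is within $\eps$ of $\pw(I)$.
\end{proof}

\section{The lower bound}\label{sec:lower}

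Let $I_0$ have variable set $U$ and constraint set $E$, and write $u_i(e)$ for the $i$th variable of $e\in E$. Fix a local solution $(p_u,\mu_e)$ in which all $p_u$ are rational and have full support, and let $\lambda$ be its value. For the first part of Theorem~\ref{thm:lower} we take it pairwise independent with $\lambda\ge\pw(I_0)-\eps/2$, as Claim~\ref{clm:compose} allows. For the second we take $\lambda\ge\lp(I_0)-\eps/2$. This is possible because, by coupling, moving each $p_u$ by total variation distance $t$ costs at most $kt$.

Replace each $u\in U$ by a set $V_u$ of $N$ copies. Here $N=\Theta(n)$ is a multiple of all denominators of the $p_u$, and any leftover variables are isolated. Let $x$ be uniformly random among the assignments whose empirical distribution on each $V_u$ is exactly $p_u$. Put
\[
w_e(a)=\frac{\mu_e(a)}{\prod_ip_{u_i(e)}(a_i)}\qquad(a\in\Sigma^k).
\]
A tuple $(v_1,\dots,v_k)\in\prod_iV_{u_i(e)}$ has \emph{weight} $w_e(x(v_1),\dots,x(v_k))$ in the \emph{planted} case, and weight $1$ in the \emph{null} case. In both cases, the tuples with any one entry fixed have average weight $1$.

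\subsection{Sampling with replacement}

We first consider a simpler oracle. On a query $(e,i,v)$ with $v\in V_{u_i(e)}$, it returns a fresh tuple for $e$ whose $i$th entry is $v$. Each such tuple has probability $N^{1-k}$ times its weight.

\begin{clm}\label{clm:chi}
There is $c>0$ such that no adaptive algorithm making at most $c\sqrt N$ oracle queries distinguishes the two cases with advantage $0.1$. If all $\mu_e$ are pairwise independent, the same holds for $cN$ queries.
\end{clm}
\begin{proof}
We may assume that the algorithm is deterministic and makes $Q$ queries. Let $\mathcal L_x$ be the likelihood ratio of its transcript under $x$ with respect to the null case. It is the product of the weights of the answers. The $\chi^2$-divergence between the two cases is $\EX_{x,x'}\EX_{\rm null}[\mathcal L_x\mathcal L_{x'}]-1$, where $x'$ is an independent copy of $x$.

Write the empirical distribution of $(x(v),x'(v))$ over $v\in V_u$ as $p_up_u^T+\Theta_u$. Let $R$ be the largest absolute value of an entry of any $\Theta_u$. Given any history, a query $(e,i,v)$ multiplies $\mathcal L_x\mathcal L_{x'}$ by a factor whose null expectation is
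\[
\sum_{a,a'}w_e(a)w_e(a')\prod_{j\ne i}\big(p_{u_j}(a_j)p_{u_j}(a_j')+\Theta_{u_j}(a_j,a_j')\big).
\]
Here $u_j=u_j(e)$, and the sum is over $a,a'$ with $a_i=x(v)$ and $a'_i=x'(v)$. Expand the product. The term with no $\Theta$ equals $1$, so the expectation is $1+O(R)$. The term that contains only $\Theta_{u_j}$ is
\[
\sum_{\sigma,\tau}\Theta_{u_j}(\sigma,\tau)\,\frac{\mu_e^{ij}(a_i,\sigma)}{p_{u_i}(a_i)p_{u_j}(\sigma)}\cdot\frac{\mu_e^{ij}(a'_i,\tau)}{p_{u_i}(a'_i)p_{u_j}(\tau)} .
\]
Under pairwise independence both fractions equal $1$, and the entries of $\Theta_{u_j}$ sum to $0$. The expectation is then $1+O(R^2)$.

These bounds hold for every query. So $\EX_{\rm null}[\mathcal L_x\mathcal L_{x'}]$ is at most $e^{O(QR)}$ in general, and at most $e^{O(QR^2)}$ under pairwise independence. By Hoeffding's inequality for sampling without replacement, $\Pr[R\ge t]\le2|U|q^2e^{-2t^2N}$. Integrating this tail shows that the divergence is below $0.01$ for $Q\le c\sqrt N$ and $Q\le cN$, respectively, if $c$ is small. The total variation distance is at most half the square root of the divergence.
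\end{proof}

\subsection{The hard instances}

Real queries differ from the oracle in two ways: they reveal degrees, and they can exhaust a list. We construct instances whose degrees are fixed in advance, and whose lists can be generated from the oracle by rejection sampling.

Let $\gamma=\eps/8$. Choose a constant $B$ such that $k\Pr[\mathrm{Poisson}((1-\gamma)B)\ge B]\le\gamma/1000$, and let $H=\lceil D/B\rceil$. For every $e$, $i$ and $v\in V_{u_i(e)}$, the list of $v$ contains $H$ \emph{buckets} of type $(e,i)$. Each bucket has $B$ \emph{slots}. The slots are filled as follows, separately for each $e$.
\begin{enumerate}
\item For each $k$-tuple of buckets, of types $(e,1),\dots,(e,k)$, create an independent Poisson number of \emph{proposals}. The mean is $(1-\gamma)B(NH)^{1-k}$ times the weight of the underlying tuple of variables. Each bucket thus lies in $\mathrm{Poisson}((1-\gamma)B)$ proposals.
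\item A bucket is \emph{overloaded} if it lies in more than $B$ proposals. Discard all proposals that meet an overloaded bucket. The rest become constraints with payoff $f_e$. Each bucket places its constraints in distinct random slots.
\item The $k$ types now have equal numbers of \emph{free} slots. Join these into $k$-tuples by uniformly random bijections. The tuples become \emph{filler} constraints with payoff $f_e$.
\end{enumerate}
The instance has exactly $m=|E|NHB=\Theta(nD)$ constraints.

\begin{clm}\label{clm:instances}
For large $D_0$ and $n$, the following hold together with probability at least $0.99$. At least a $\gamma/2$ fraction of the slots of each type are free. The codegree is as stated in Theorem~\ref{thm:lower}. The value is at least $\lambda-3\gamma$ in the planted case, and at most $\val(I_0)+4\gamma$ in the null case.
\end{clm}
\begin{proof}
With probability $1-o(1)$, each $e$ has between $(1-2\gamma)NHB$ and $(1-\gamma/2)NHB$ proposals. This gives the first statement. Given that a proposal is present, the other proposals in any one of its buckets again number $\mathrm{Poisson}((1-\gamma)B)$. So at most $\gamma m/1000$ proposals are discarded in expectation, and at most $\gamma m$ with probability $0.999$. There are then at most $3\gamma m$ fillers.

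In the planted case, the total payoff of $x$ on the proposals has mean $(1-\gamma)\lambda m$ and variance at most $m$. This gives the lower bound on the value. In the null case, fix an assignment $y$. Its mean payoff on a proposal for a uniform $e$ is the expected value of a random assignment to $I_0$, namely the one that gives each $u$ the value of $y$ on an independent uniform copy. So its total payoff on the proposals has mean at most $\val(I_0)m$. By the Chernoff bound for Poisson sums, it exceeds the mean by $\gamma m$ with probability $e^{-\Omega(\gamma^2m)}$. For large $D_0$ we may take a union bound over all $q^n$ assignments. Adding the fillers gives the upper bound.

Finally, fix two variables, a constraint $e$ and two positions. The number of proposals with these variables in these positions is Poisson with mean $O(D/n)$. Given the proposals and the first statement, the number of such fillers is hypergeometric with mean $O(D/n)$. Each count is at least $t$ with probability at most $(O(D/n))^t/t!$. This is at most $n^{-3}$ for some $t=O(\log n+D/n)$, and for $t=400$ if $D\le n^{0.99}$. A union bound completes the proof.
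\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We simulate an algorithm that makes $Q\le\gamma N/4$ queries, using the oracle of Claim~\ref{clm:chi}. Degree queries have fixed answers. A uniform constraint is the content of a uniform slot. So it suffices to answer queries for slots.

To \emph{open} a bucket of $v$ of type $(e,i)$ for the first time, make $\mathrm{Poisson}((1-\gamma)B)$ oracle queries $(e,i,v)$. In each answer, give each other variable a uniform bucket of the appropriate type. Drop the answers that meet a previously opened bucket. By Poisson thinning, the remaining answers have exactly the distribution of the proposals through this bucket that avoid all previously opened buckets. Its other proposals are already known.

To \emph{resolve} a bucket, open it. If it is not overloaded, also open the at most $(k-1)B$ buckets that share a proposal with it. We now know which of its proposals survive, and we assign their slots. All these choices are stored.

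To answer a query for a slot, resolve its bucket. If the slot holds a proposal, or a filler created earlier, return it. Otherwise create a filler. For each other position, draw uniform slots of that type, resolving their buckets, until one is free and not yet in a filler. Given the outcome of Steps~1 and~2, the chosen slot is uniform among the eligible ones. Hence the simulation is exact in both cases.

When a $\gamma/2$ fraction of the slots are free, each draw succeeds with probability at least $\gamma/4$. So $O(Q)$ buckets are opened in expectation, and each uses an independent Poisson number of oracle queries with constant mean. By Markov's inequality, we can abort after $O(Q)$ oracle queries at an additional failure probability of $0.01$. By Claim~\ref{clm:instances}, an algorithm for the promise problem then gives advantage at least $1/3-0.04$. Claim~\ref{clm:chi} gives both lower bounds.
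\end{proof}

\subsection{Putting the bounds together}

We need one more algorithm, which is a version of Yoshida's~\cite{Yos} for unbounded degrees.

\begin{clm}\label{clm:lp}
The value $\lp(I)$ can be estimated to within $\pm\eps$ with $O(n/d)$ queries.
\end{clm}
\begin{proof}
Let $F_f(p_1,\dots,p_k)$ be the maximum of $\EX_\mu[f]$ over all $\mu$ with these marginals. By LP duality it is a minimum of finitely many affine functions, so it has bounded supergradients $(\nabla_iF_f)_{i\le k}$. The value $\lp(I)$ is the maximum of the concave function $\EX_CF_{f_C}(p(v_1),\dots,p(v_k))$ over all predictors. This is a convex set of diameter $O(1)$ in $L^2(\pi)$, and projection onto it acts on each variable separately.

For each $v$, draw a uniform pair $(C,i)$ with $v_i(C)=v$ and take $k\nabla_iF_{f_C}$. This is a bounded unbiased estimate of a supergradient. After $O(\eps^{-2})$ steps of projected stochastic gradient ascent, the average iterate is within $\eps/200$ of the optimum in expectation. It is therefore within $\eps/2$ with probability $0.99$. It can be evaluated at any variable by a recursion that uses $O(1)$ queries. We estimate its objective value on $O(1)$ constraints from the sampler of Claim~\ref{clm:pool}.
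\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
A random assignment shows that $\val(I)$ is at least a positive constant depending on $\cF$. If $|Z-\mathsf R(I)|\le\eps$, then
\[
\rho_{\mathsf R}(\val(I)-2\eps)\le\rho_{\mathsf R}(Z-\eps)\le\val(I).
\]
So Claim~\ref{clm:lp} and Theorem~\ref{thm:upper} give the upper bounds in the first two columns. For the third, $O(n)$ constraints from the sampler estimate the values of all $q^n$ assignments.

If $\rho>\rho_{\mathsf R}$, there are $I_0$ and $\eps>0$ with $\val(I_0)+\eps<\rho(\mathsf R(I_0)-\eps)$. A $\rho$-approximation then solves the promise problem of Theorem~\ref{thm:lower}. For $D=n\log n$, the instances of that theorem have density $\Omega(n)$.
\end{proof}

\section{Adaptation to sublinear running time}\label{sec:time}

We now prove Theorem~\ref{thm:time}. Call a matrix $Z$ \emph{admissible} if it is positive semidefinite and its diagonal entries are at most $1$. We use two known results. The first is Grothendieck's inequality: for admissible $Z$ and any real $A$, we have $|\langle A,Z\rangle|\le2\max_{s,s'}s^TAs'$, where $s,s'$ range over sign vectors. The second is a fast solver.

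\begin{thm}[{\cite[Theorem 1]{LP}, building on~\cite{AK}}]\label{thm:solver}
Let $\eta>0$ be a constant. Given a symmetric matrix $A$ with $t$ nonzero entries and no zero row, one can find in time $\tO(t)$, with high probability, an admissible $Z$ that maximizes $\langle A,Z\rangle$ up to an additive $\eta\sum_{i,j}|A_{ij}|$.
\end{thm}

The solution in~\cite{LP} is a diagonally scaled matrix exponential. The Johnson--Lindenstrauss sketch used there turns it, within the same time bound, into vectors of polylogarithmic dimension, changing each entry by $O(\eta)$. We therefore regard $Z$ as the Gram matrix of such vectors, rescaled to lie in the unit ball. Repetition makes the failure probability an arbitrarily small constant.

\subsection{Quadratic majorants}

\begin{dfn}
Fix $R\ge1$. Let $\cQ_f$ be the set of polynomials in $y_1,\dots,y_k\in\mathbb R^\Sigma$ of the form
\[
Q(y)=c+\sum_i\ell_i^Ty_i+\sum_{i<j}y_i^TB_{ij}y_j-\sum_iy_i^TD_iy_i
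\]
that satisfy $Q(e_{a_1},\dots,e_{a_k})\ge f(a)$ for all $a\in\Sigma^k$. We require that the entries of $\ell_i$ and $B_{ij}$ lie in $[-R,R]$, that $0\preceq D_i\preceq R\cdot\Id$, and that $|c|\le1+2k^2R$.

A \emph{pseudo-assignment} is a positive semidefinite matrix $Y$, indexed by $\{0\}\cup(V\times\Sigma)$, with $Y_{00}=1$. For a constraint $C$, the number $Q[Y_C]$ is obtained from $Q$ by substituting the block $Y_{v_i0}$ for $y_i$, and the block $Y_{v_iv_j}$ for $y_iy_j^T$.
\end{dfn}

Each $\cQ_f$ is compact and convex. The next claim shows that doing well against all majorants implies a large SDP value.

\begin{clm}\label{clm:round}
For every $\eps\in(0,1)$ there is $R$ such that the following holds for every pseudo-assignment $Y$. Some sub-instance $I'$ with at least $(1-\eps)m$ constraints satisfies
\[
\sdp(I')\ge\EX_C\Big[\min_{Q\in\cQ_{f_C}}Q[Y_C]\Big]-2\eps .
\]
\end{clm}
\begin{proof}
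For a distribution $\mu$ on $\Sigma^k$, let
\[
\mathsf{err}_C(\mu)=\sum_i|Y_{v_i0}-\mu^i|_1+\sum_{i<j}|Y_{v_iv_j}-\mu^{ij}|_1+\sum_i\mathrm{tr}\big(Y_{v_iv_i}-\diag(\mu^i)\big)_+ .
\]
Here $|\cdot|_1$ is the entrywise $\ell_1$ norm, and $(\cdot)_+$ is the positive semidefinite part. Given the non-constant part $Q_0$ of a majorant, the least allowed constant term is $\max_\mu\EX_\mu[f_C-Q_0]$. By the minimax theorem,
\[
\min_QQ[Y_C]=\max_\mu\min_{Q_0}\big(\EX_\mu[f_C]+Q_0[Y_C]-\EX_\mu[Q_0]\big)=\max_\mu\big(\EX_\mu[f_C]-R\cdot\mathsf{err}_C(\mu)\big).
\]
Let $\mu_C$ attain this maximum. We may assume that the average of the maxima is nonnegative, since otherwise the claim is trivial. Then $\EX_C[\mathsf{err}_C(\mu_C)]\le1/R$. Let $I'$ consist of the constraints with error at most $\kappa=1/(\eps R)$. By Markov's inequality there are at least $(1-\eps)m$ of them.

For each variable $v$ that occurs in $I'$, let $p_v$ be its marginal in one $\mu_C$ with $C\in I'$. The matrix with blocks $K_{uv}=Y_{uv}-Y_{u0}Y_{v0}^T$ is positive semidefinite. For $C\in I'$ and $i\ne j$, we have
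\[
K_{v_iv_j}=\mu_C^{ij}-\mu_C^i(\mu_C^j)^T+O(\kappa)\qquad\text{and}\qquad K_{v_iv_i}\preceq\Cov(p_{v_i})+O(\kappa)\Id ,
\]
with constants that depend only on $k$ and $q$.

Let $\gamma=\eps/(2k)$, and let $\Pi$ be the orthogonal projection onto the vectors in $\mathbb R^\Sigma$ with sum $0$. Put $K'_{uv}=(1-\gamma)^2\Pi K_{uv}\Pi$. The matrices $p_{v_i}^\gamma(p_{v_j}^\gamma)^T+K'_{v_iv_j}$ form a pair system. The covariances between coordinates of $\mu_C$ are unchanged by $\Pi$, and noise multiplies them by $(1-\gamma)^2$. So this pair system is within $O(\kappa)$ of the pair marginals of $\mu_C^\gamma$. For large $R$, Claim~\ref{clm:repair} realizes it by a distribution $\mu'_C$ within distance $\eps$ of $\mu_C$. Also, for large $R$,
\[
K'_{vv}\preceq(1-\gamma)\Cov(p_v)+(\gamma/q)\Pi\preceq\Cov(p_v^\gamma),
\]
since $\Cov$ is concave and equals $\Pi/q$ at the uniform distribution. Raising each diagonal block of $K'$ to $\Cov(p_v^\gamma)$ keeps it positive semidefinite. Hence $(p_v^\gamma,\mu'_C)$ is an SDP solution of $I'$. Its value is at least $\EX_{C\in I}\EX_{\mu_C}[f_C]-2\eps$.
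\end{proof}

\subsection{Responding to fixed majorants}

Fix $\eps$, and take $R$ from Claim~\ref{clm:round}. Suppose that a majorant $Q_C\in\cQ_{f_C}$ is given for every constraint. For $y:V\to\mathbb R^\Sigma$, let $\Lambda(y)=\EX_C\,Q_C(y(v_1),\dots,y(v_k))$. As before, $X(v)=e_{x(v)}$ for an optimal assignment $x$, so that $\Lambda(X)\ge\val(I)$.

\begin{clm}\label{clm:linear}
There is a constant $L\ge1$, depending only on $\cF$ and $\eps$, such that the following holds for every constant $\zeta>0$. Using $O(1)$ fresh tables, with landmark set $S$, one can define a linear map $z\mapsto y^z$ from $(\mathbb R^\Sigma)^S$ to $(\mathbb R^\Sigma)^V$ with these properties.
\begin{enumerate}
\item Each coordinate of $y^z(v)$ is a linear form in $z$ with $O(1)$ terms, whose coefficients have absolute sum at most $L$. It is computable from $O(1)$ lists and $O(1)$ of the majorants.
\item With probability at least $1-\zeta$, the choice $z=X|_S$ gives $\Lambda(y^z)\ge\val(I)-4\eps$.
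\end{enumerate}
\end{clm}
\begin{proof}
Put $B_{ji}=B_{ij}^T$. For an arc $a=(C,i,j)$, use the coefficients of $Q_C$ to define $D_a=kD_i$, and the $(q+1)\times q$ matrix $W_a$ with first row $k\ell_i^T$ and remaining rows $\binom k2B_{ji}$. Define operators by
\[
(Wy)(w)=\EX[W_a\,y(\tl(a))\mid\hd(a)=w],\qquad(Dy)(v)=\EX[D_a\mid\tl(a)=v]\,y(v).
\]
Split $W$ into its first row $W_0$ and the rest, $W_1$. Then $W_1$ is self-adjoint, $0\preceq D\preceq kR\cdot\Id$, and
\begin{equation}\label{eq:Lambda}
\Lambda(y)=\bar c+\langle1,W_0y\rangle+\langle y,W_1y\rangle-\langle y,Dy\rangle,
\end{equation}
where $\bar c$ is the average constant term.

\emph{An exact iteration.} Consider the convex function
\[
\Phi(y)=\langle y,Dy\rangle+\eps\|y\|^2+\Gamma\|W(y-X)\|^2 ,
\]
for a constant $\Gamma$ to be chosen. Let $b_0=kR+2$. If $\Phi(y)\le\Phi(X)+\eps$, then
\[
\langle y,Dy\rangle\le\langle X,DX\rangle+2\eps,\qquad\|y\|^2\le b_0/\eps,\qquad\|W(y-X)\|^2\le b_0/\Gamma .
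\]
We also have $\langle X,W_1X\rangle-\langle y,W_1y\rangle=\langle X+y,W_1(X-y)\rangle$. So by~\eqref{eq:Lambda}, for large $\Gamma$,
\[
\Lambda(X)-\Lambda(y)\le2\eps+\big(2+\sqrt{b_0/\eps}\big)\sqrt{b_0/\Gamma}\le3\eps .
\]
The gradient of $\Phi$ is $O(1)$-Lipschitz. Gradient descent from $y_0=0$, with a small constant step $\alpha$, therefore satisfies $\Phi(y_t)\le\Phi(X)+\|X\|^2/(2\alpha t)$. Since $\|X\|=1$, after $t_0=\lceil1/(2\alpha\eps)\rceil$ steps we have $\Lambda(y_{t_0})\ge\val(I)-3\eps$. Explicitly, a step is
\begin{equation}\label{eq:gd}
y_{t+1}(v)=y_t(v)-2\alpha\,\EX_{(a,b)}\Big[(D_a+\eps\Id)\,y_t(v)+\Gamma W_a^TW_b\,(y_t-X)(\tl(b))\Big],
\end{equation}
where $(a,b)$ is a random wedge from $v$.

\emph{The sampled iteration.} In each step of~\eqref{eq:gd}, replace the expectation by the average over the list of $v$ in a fresh invocation of \textsf{Build-Table}$(\xi)$. Now $X$ is evaluated only at landmarks, and we replace it by $z$. Call the iterates $y^z_t$, and let $y^z=y^z_{t_0}$. The iterates are linear in $z$. Each step takes a bound $L'$ on the absolute sum of coefficients to $O(L'+1)$, with a constant independent of $\xi$. This proves the first item, with $L$ independent of $\xi$. The same $L$ bounds all coordinates of the exact iterates.

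Take $z=X|_S$, and let $E_t=\EX\,\EX_{v\sim\pi}|y_t^z(v)-y_t(v)|_1$. With $y_t^z$ in place of $y_t$, the bracket in~\eqref{eq:gd} is a bounded function of the wedge, and it is fixed before the next table is drawn. Apply Claim~\ref{clm:wedge} to each of its coordinates, and recall that the end of a random wedge from $v\sim\pi$ has distribution $\pi$. This gives $E_{t+1}=O(E_t+\xi)$. Hence $\EX|\Lambda(y^z)-\Lambda(y_{t_0})|=O(\xi)$, where all these constants are independent of $\xi$. The second item follows from Markov's inequality, for small $\xi$.
\end{proof}

\begin{clm}\label{clm:respond}
Let $\zeta>0$ be a constant, and assume a sufficiently accurate sampler. Using $O(1)$ tables, $O(n/d)$ evaluations of lists and majorants, and $\tO(n/d)$ further time, we can compute a number $\lambda$ and an implicit pseudo-assignment $Y$ with entries in $[-L^2,L^2]$. With probability at least $1-3\zeta$,
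\[
\EX_C\,Q_C[Y_C]\ge\val(I)-6\eps\qquad\text{and}\qquad\big|\lambda-\EX_C\,Q_C[Y_C]\big|\le\eps .
\]
Each entry of $Y$ is computable from $O(1)$ lists and majorants, in $\tO(1)$ further time.
\end{clm}
\begin{proof}
Let $\mathcal M$ be the matrix of the linear map $(z_0,z)\mapsto(z_0,y^z)$ from Claim~\ref{clm:linear}. Let $c_C$ be the constant term of $Q_C$, and write
\[
Q_C(y^z(v_1),\dots,y^z(v_k))=c_C+(1,z)^TA_C\,(1,z).
\]
Here $A_C$ is symmetric, has $O(1)$ nonzero entries of absolute sum $O(RL^2)$, and has $(A_C)_{00}=0$. If $Z$ is admissible and $Z_{00}=1$, then $Y=\mathcal MZ\mathcal M^T$ is a pseudo-assignment with entries in $[-L^2,L^2]$, and $Q_C[Y_C]=c_C+\langle A_C,Z\rangle$.

Let $A=\EX_C[A_C]$. Let $\widehat A$ and $\widehat c$ be the averages of $A_C$ and $c_C$ over $O(n/d)$ fresh constraints from the sampler. These matrices have $1+q|S|=O(n/d)$ rows. By Hoeffding's inequality and a union bound, with probability $1-\zeta$ we have $|\widehat c-\bar c|\le\eps/2$, and $s^T(\widehat A-A)s'\le\eps/4$ for all sign vectors $s,s'$. By Grothendieck's inequality,
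\[
|\langle\widehat A-A,Z\rangle|\le\eps/2\qquad\text{for every admissible $Z$.}
\]
Apply Theorem~\ref{thm:solver} to the nonzero rows and columns of $\widehat A$, obtaining $Z$ that is optimal up to $\eps$ with probability $1-\zeta$. Raise $Z_{00}$ to $1$, which does not change the objective. Return $Y=\mathcal MZ\mathcal M^T$ and $\lambda=\widehat c+\langle\widehat A,Z\rangle$.

The bound on $\lambda$ is immediate. For $z=X|_S$, the matrix $Z^*=(1,z)(1,z)^T$ is admissible. Therefore
\[
\EX_C\,Q_C[Y_C]=\bar c+\langle A,Z\rangle\ge\bar c+\langle A,Z^*\rangle-2\eps=\Lambda(y^z)-2\eps\ge\val(I)-6\eps .\qedhere
\]
\end{proof}

\subsection{Choosing the majorants}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
For each $f$, fix a finite set $\cQ'_f\subseteq\cQ_f$ with the following property. Every $Q\in\cQ_f$ has some $Q'\in\cQ'_f$ such that $|Q[Y_C]-Q'[Y_C]|\le\eps$ whenever the entries of $Y$ lie in $[-L^2,L^2]$.

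The algorithm runs for $T$ rounds. Each constraint $C$ implicitly runs the multiplicative weights algorithm, with expert set $\cQ'_{f_C}$. In round $t$, let $Q_C^t\in\cQ_{f_C}$ be the weighted average of its experts. Apply Claim~\ref{clm:respond} to these majorants, with fresh randomness and $\zeta=1/(100T)$, obtaining $Y^t$ and $\lambda_t$. Expert $Q$ then suffers the loss $Q[Y^t_C]$.

The losses are bounded, and the bound does not depend on $T$, because $L$ does not depend on $\zeta$. The average regret of multiplicative weights is thus $O(1/\sqrt T)$ for every sequence of losses~\cite{AHK}. Choose a constant $T$ that makes it at most $\eps$, and then choose the accuracy of the sampler. The pseudo-assignment $\bar Y=\frac1T\sum_tY^t$ satisfies, for every $C$,
\[
\frac1T\sum_tQ^t_C[Y^t_C]\le\min_{Q\in\cQ_{f_C}}Q[\bar Y_C]+2\eps .
\]
Let $\bar\lambda=\frac1T\sum_t\lambda_t$. By Claims~\ref{clm:round} and~\ref{clm:respond}, with probability at least $0.9$,
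\[
\val(I)-7\eps\le\bar\lambda\le\sdp(I')+5\eps
\]
for a sub-instance $I'$ with at least $(1-\eps)m$ constraints. Since $\val(I)\ge(1-\eps)\val(I')\ge(1-\eps)\rho_\sdp\,\sdp(I')$, the number $(1-\eps)\rho_\sdp(\bar\lambda-5\eps)$ is a $\rho$-approximation when $\eps$ is small.

It remains to bound the cost. Evaluating $Q^t_C$ requires $O(1)$ entries of $Y^1,\dots,Y^{t-1}$. An entry of $Y^t$ requires $O(1)$ lists and $O(1)$ majorants of round $t$. By induction on $t\le T=O(1)$, every evaluation takes $O(\sqrt d)$ queries and $\tO(\sqrt d)$ time. The algorithm builds $O(1)$ tables and performs $O(n/d)$ evaluations. In total it uses $O(n/\sqrt d)$ queries and $\tO(n/\sqrt d)$ time.
\end{proof}

\end{document}
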